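\documentclass[a4paper,12pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{palatino}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Res}{\operatorname{Res}}

\title{On the classification of lines in the affine plane\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a field of characteristic $p>0$ and let $f\in k[X,Y]$ be a line, i.e., $k[X,Y]/(f)=k^{[1]}$. Examples of Segre and Nagata show that $f$ need not be a coordinate. It has long been conjectured that every line is obtained from a coordinate by automorphisms and relative Frobenius maps of the plane, and it has remained open whether the translates $f-\lambda$ are again lines.

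In this paper, we prove the conjecture. For perfect $k$, we show that all translates of a line are lines, and we list all closed embeddings of $\A^1$ in $\A^2$ by means of three elementary operations. This completes the Abhyankar--Moh--Suzuki Epimorphism Theorem in positive characteristic.

We also extend the Jung--van der Kulk Theorem: over an algebraically closed field of characteristic $p$, every injective polynomial self-map of the plane is a composite of automorphisms and copies of the map $(x,y)\mapsto(x,y^p)$.
\end{abstract}

\section{Introduction}

In this paper $k$ is a field, of characteristic $p>0$ unless stated otherwise. The notation $B=R^{[n]}$ means that $B$ is a polynomial ring in $n$ variables over the ring $R$. A polynomial $f\in k[X,Y]$ is a {\it line} if $k[X,Y]/(f)=k^{[1]}$, and a {\it coordinate} if $k[X,Y]=k[f]^{[1]}$. A line which is not a coordinate is called {\it non-trivial}.

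The first case of the Epimorphism Problem is the following.

\medskip
\noindent
{\bf Question 1.} What are the lines in $k[X,Y]$? Equivalently, which pairs $u,w\in k[t]$ satisfy $k[u,w]=k[t]$?

\medskip

In characteristic zero, S.S. Abhyankar and T.T. Moh (\cite{AM}) and M. Suzuki (\cite{Suz}) proved that every line is a coordinate. Abhyankar and Moh obtained this from a statement on degrees.

\medskip
\noindent
{\bf Theorem A.} {\it Let $k$ be any field and $k[u,w]=k[t]$, where $m=\deg u$ and $n=\deg w$ satisfy $0<m\leqslant n$. If the characteristic of $k$ does not divide $\gcd(m,n)$, then $m\mid n$.}

\medskip

The hypothesis on the characteristic is necessary. B. Segre (\cite{Se}) and M. Nagata (\cite{Na}) had found non-trivial lines, such as the one parametrised by
\begin{equation}\label{SN}
u=t^{p^e},\qquad w=t+t^{sp},\qquad\text{where } p^e\nmid sp \text{ and } sp\nmid p^e .
\end{equation}
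Non-trivial lines later became important in higher dimensions. N. Gupta (\cite{adv}) showed that for each non-trivial line $f\in k[Z,T]$, the ring
\begin{equation}\label{A}
A(r_1,\ldots,r_d,f)=\frac{k[X_1,\ldots,X_d,Y,Z,T]}{(X_1^{r_1}\cdots X_d^{r_d}Y-f(Z,T))},\qquad r_i>1,
\end{equation}
is a counterexample to the Zariski Cancellation Problem. P. Ghosh and N. Gupta (\cite[Theorem 4.3]{GG}) proved that the isomorphism class of this ring determines $f$, up to a scalar and an automorphism of $k[Z,T]$. Knowing this family of counterexamples thus amounts to answering Question 1.

The work on Question 1 in characteristic $p$, notably by R. Ganong (\cite{Ga1}, \cite{Ga3}) and Moh (\cite{Mo2}), has centred on two problems; see \cite{Ga4} for a survey. We state them for algebraically closed $k$.

\medskip
\noindent
{\bf Question 2.} If $f$ is a line, is $f-\lambda$ a line for every $\lambda\in k$?

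\medskip
\noindent
{\bf Question 3.} Is every line obtained from a coordinate by a succession of automorphisms and relative Frobenius maps of the plane?

\medskip

An affirmative answer to Question 3 is the conjecture recorded in the introduction of \cite{Ga3}, where it is attributed to several people independently. Ganong proved that Question 2 has an affirmative answer for a given line $f$ if and only if $f$ is a coordinate of $k[X^q,Y^q,f]$ for some power $q$ of $p$. All known lines had this property, but the general case was open (see \cite[Section 1]{Da2}).

We answer all three questions. Our first result says what happens when the conclusion of Theorem A fails (Theorem \ref{degree}).

\medskip
\noindent
{\bf Theorem B.} {\it Let $k[u,w]=k[t]$, where $m=\deg u$ and $n=\deg w$ satisfy $0<m\leqslant n$. Then at least one of the following holds:
\begin{enumerate}
\item[\rm(i)] $m\mid n$.
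\item[\rm(ii)] $u\in k[t^p]$.
\item[\rm(iii)] $w-Q(u)\in k[t^p]$ for some $Q\in k^{[1]}$ with $\deg Q(u)<m+n$.
\end{enumerate}}

From this we deduce affirmative answers to Questions 2 and 3 (Theorem \ref{tower}).

\medskip
\noindent
{\bf Theorem C.} {\it Let $f$ be a line in $k[X,Y]$ and put $R_i=k[X^{p^i},Y^{p^i},f]$ for $i\geqslant0$.
\begin{enumerate}
\item[\rm(i)] For every $i$ there exist $x_i,y_i$ such that
$$
R_i=k[x_i,y_i],\qquad f\in x_i+k[x_i^p,y_i^p],\qquad R_{i+1}=k[x_i,y_i^p].
$$
\item[\rm(ii)] $f$ is a coordinate of $R_r$ for some $r$.
\item[\rm(iii)] If $k$ is perfect, then $f-\lambda$ is a line for every $\lambda\in k$.
\end{enumerate}}

We also obtain an explicit answer to Question 1 (Theorem \ref{list}).

\medskip
\noindent
{\bf Theorem D.} {\it Let $k$ be perfect. A pair of polynomials generates $k[t]$ if and only if, up to an automorphism of the plane, it is obtained from $(0,t)$ by a finite sequence of the following operations, where $Q\in k^{[1]}$ is arbitrary:
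\begin{enumerate}
\item[\rm(I)] $(u,w)\mapsto(u+Q(w),\,w)$.
\item[\rm(II)] $(u,w)\mapsto(u,\,w+Q(u^p))$.
\item[\rm(III)] $(u,w)\mapsto(u^p,\,w)$.
\end{enumerate}}

For instance, \eqref{SN} arises by applying (I), then (II), and then (III) $e$ times.

The method also determines all purely inseparable endomorphisms of the plane (Theorem \ref{inj}). The case of degree $p$ is Ganong's theorem on Frobenius sandwiches (\cite{Ga2}); higher degrees were investigated by D. Daigle (\cite{Da1}).

\medskip
\noindent
{\bf Theorem E.} {\it Let $k$ be algebraically closed. Every injective polynomial map $k^2\to k^2$ is a composite of affine automorphisms, triangular automorphisms and copies of $(x,y)\mapsto(x,y^p)$.}

\medskip

The proofs have two independent parts. In section 3, we consider a polynomial $f$ whose geometric generic fibre is parametrised by polynomials, and show that $\partial f/\partial y=0$ in suitable coordinates. The starting point is a derivation of negative degree, as in R. Rentschler's work in characteristic zero (\cite{Re}). In characteristic $p$ the leading form of this derivation does not suffice, and we compare it with a triangular derivation along a whole sequence of blow-ups at infinity. The two numerical functions used in the comparison are versions of the skewness and thinness of C. Favre and M. Jonsson (\cite{FJ}).

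In section 4, we prove that every line satisfies the hypothesis of section 3. A count of Euler characteristics, of the kind used by Suzuki over $\mathbb C$, shows that the first cohomology group of the generic fibre is tamely ramified at $f=0$. A computation at infinity shows that its tame part is zero. Hence the group vanishes.

Theorems B, C and D are proved in section 5. Section 6 contains Theorem E and an application to the rings \eqref{A}. The next section collects the results which we quote.

\section{Preliminaries}

The group of units of a ring $R$ is denoted by $R^*$. Subscripts denote partial derivatives, and $u'$ is the derivative of a polynomial $u$ in one variable. In this section $k$ is algebraically closed.

We first recall a standard fact on plane branches, valid in every characteristic (cf. \cite{Cam}).

\begin{lem}\label{branch}
Let $g\in k[[\xi,\zeta]]$ be irreducible and divisible by neither $\xi$ nor $\zeta$. Put $\mu=\ord g(0,\zeta)$ and $\mu^*=\ord g(\xi,0)$, and write $\mu^*/\mu=r/s$ in lowest terms. Then $\mu$ and $\mu^*$ are the orders of $\xi$ and $\zeta$ on the normalisation of the branch $g=0$. The Newton polygon of $g$ is a single segment, and the sum of the terms of $g$ on it is a constant multiple of $(\zeta^s-c\xi^r)^{\mu/s}$ for some $c\in k^*$.
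\end{lem}

The next two results will be used only in section 4. Fix a prime $\ell\neq p$, and let $\chi$ denote the $\ell$-adic Euler characteristic with compact supports. The Swan conductor $\Sw_\lambda$ of an $\ell$-adic representation at a point $\lambda$ of a curve is a non-negative integer. It is zero if and only if the wild inertia group at $\lambda$ acts trivially. The following is the Grothendieck--Ogg--Shafarevich formula (\cite{Ra}).

\begin{thm}\label{gos}
Let $\cF$ be a constructible $\Ql$-sheaf on $\A^1_k$ with geometric generic stalk $V$. Then
$$
\chi(\A^1,\cF)=\dim V+\sum_{\lambda\in k}(\dim\cF_\lambda-\dim V)-\sum_{\lambda\in\bP^1(k)}\Sw_\lambda(V).
$$
\end{thm}

For a positive integer $N$, let $[N]$ denote the largest divisor of $N$ prime to $p$. We need the tame form of A'Campo's formula (\cite[Expos\'e I, 3.3]{SGA7}; see also \cite[Section 2]{Ni}).

\begin{thm}\label{acampo}
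Let $\phi:S\to\bP^1$ be a surjective morphism from a smooth projective surface over $k$, with geometric generic fibre $\overline C$. Suppose that $\phi^*(0)=\sum N_iE_i$ has simple normal crossings, and put $E_i^\circ=E_i\setminus\bigcup_{j\neq i}E_j$. If $P$ is the wild inertia group at $0$, then
$$
\sum_j(-1)^j\dim H^j(\overline C,\Ql)^P=\sum_i[N_i]\,\chi(E_i^\circ).
$$
\end{thm}

\begin{rem}
Our curve $\overline C$ may be singular, so we recall why the formula does not require it to be smooth. By proper base change, the left side is the Euler characteristic of $\phi^{-1}(0)$ with coefficients in the tame nearby cycles. Grothendieck's computation of these uses only purity for the normal crossings divisor $\phi^{-1}(0)$ on the smooth surface $S$. On $E_i^\circ$ they are concentrated in degree $0$, where they form the direct image of $\Ql$ under an \'etale Kummer cover of degree $[N_i]$. This cover is tame, so $E_i^\circ$ contributes $[N_i]\chi(E_i^\circ)$. At a crossing point they lie in degrees $0$ and $1$ and have equal ranks, so the point contributes $0$.
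\end{rem}

\section{Pencils of polynomial curves}

Throughout this section, $k\subset L$ are algebraically closed fields, and $R$ and $f$ satisfy
\begin{equation}\label{setting}
R=k[x,y]=k^{[2]}\subset L[t],\qquad R\not\subset L,\qquad f\in R\cap L,\qquad (f_x,f_y)\neq(0,0).
\end{equation}
We put $K=k(x,y)$, $m=\deg_tx$ and $n=\deg_ty$. Our aim is the following result.

\begin{thm}\label{pencil}
Suppose $0<m<n$ and $m\nmid n$. Then either $f_y=0$, or $f_x+Q'(x)f_y=0$ for some $Q\in k^{[1]}$ with $m\deg Q<m+n$.
\end{thm}

Replacing $L[t]$ by a subring $L[t^{p^j}]$ divides all degrees by the same number. We may therefore assume that $R\not\subset L[t^p]$. Consider the derivation
$$
D=\frac{f_y\,\partial_x-f_x\,\partial_y}{\gcd(f_x,f_y)}
$$
of $R$, and extend it to $K$.

\begin{lem}\label{neg}
$\deg_t(Dg)<\deg_tg$ for every $g\in K^*$.
\end{lem}

\begin{proof}
As $Dx$ and $Dy$ are coprime in $R$, the ring $R/(Dx,Dy)$ has finite dimension over $k$. So the ideal $(Dx,Dy)$ contains a non-zero element of $k[f]\subset L$, and $Dx,Dy$ are comaximal in $L[t]$. Differentiating $f\in L$ with respect to $t$, we get $x_t\,Dy=y_t\,Dx$. Hence $(x_t,y_t)=\rho\cdot(Dx,Dy)$ for some $\rho\in L[t]$, and $\rho\neq0$ because $R\not\subset L[t^p]$. Thus $\rho\,Dg=g_t$ for all $g\in K$, which gives the assertion.
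\end{proof}

We now fix some notation, assuming only that $0<m\leqslant n$. Let $e=\gcd(m,n)$, $a=m/e$ and $b=n/e$. Let $v$ be the valuation $-\deg_t/e$ of $L(t)$; its residue field is $L$. Then $v(x)=-a$, $v(y)=-b$, and
\begin{equation}\label{vv}
v(g)\leqslant0\quad(0\neq g\in R),\qquad\qquad v(Dg)>v(g)\quad(g\in K^*).
\end{equation}
Let $\wt$ be the weighted degree on $R$ with $\wt x=a$ and $\wt y=b$. Let $c_0\in L^*$ be the residue of $\theta_0=y^a/x^b$. The weighted leading form of $f$ is a monomial times a product of binomials $y^a-cx^b$ with $c\in k^*$. It vanishes at the leading coefficients of $x,y\in L[t]$, because $\deg_tf=0$. Therefore
\begin{equation}\label{c0}
c_0\in k^*.
\end{equation}
We put $h=y^a-c_0x^b$.

Next we construct pairs $(\xi_i,\zeta_i)$ generating $K$ over $k$, which follow the centre of $v$. Choose integers $\alpha,\beta$ with $\alpha a+\beta b=-1$, and set $\xi_0=x^\alpha y^\beta$, $\zeta_0=\theta_0-c_0$. Then $v(\xi_0)=1$, $v(\zeta_0)>0$ and
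\begin{equation}\label{xy}
x=\xi_0^{-a}\theta_0^{\beta},\qquad y=\xi_0^{-b}\theta_0^{-\alpha}.
\end{equation}
Suppose that $\xi_i,\zeta_i$ have been defined and have positive values. Put
$$
\varepsilon_i=v(\xi_i),\qquad\gamma_i=\min\{v(\xi_i),v(\zeta_i)\},\qquad \gamma_i/\varepsilon_i=r/s\ \text{ in lowest terms}.
$$
Thus $r=s=1$ or $1\leqslant r<s$. Choose integers $\alpha_i,\beta_i$ with $\alpha_is+\beta_ir=1$, taking $(\alpha_i,\beta_i)=(1,0)$ if $r=s=1$. Set $\xi_{i+1}=\xi_i^{\alpha_i}\zeta_i^{\beta_i}$ and $\theta_{i+1}=\zeta_i^s/\xi_i^r$. Then
\begin{equation}\label{step}
\xi_i=\xi_{i+1}^s\theta_{i+1}^{-\beta_i},\qquad\zeta_i=\xi_{i+1}^r\theta_{i+1}^{\alpha_i},\qquad\varepsilon_{i+1}:=v(\xi_{i+1})=\varepsilon_i/s.
\end{equation}
We have $v(\theta_{i+1})\geqslant0$, with equality if $r<s$. If the residue of $\theta_{i+1}$ lies in $k$, we call it $c_{i+1}$, put $\zeta_{i+1}=\theta_{i+1}-c_{i+1}$ and continue. Otherwise we put $N=i+1$, $c_N=1$, $\zeta_N=\theta_N-1$ and stop. For the moment we allow $N=\infty$.

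Let $\cO_i$ be the localisation of $k[\xi_i,\zeta_i]$ at $(\xi_i,\zeta_i)$, and let $S_i=\cO_i[\xi_i^{-1}]$. Note that $\theta_{i+1}\in\cO_{i+1}^*$ if $r<s$. By \eqref{xy} and \eqref{step}, the rings $S_0\subset S_1\subset\cdots$ are localisations of $R$, and $\cO_{i+1}$ dominates $\cO_i$. The maximal ideal of $\cO_i$ generates $\pi_i\cO_{i+1}$, where
$$
\pi_i=\xi_i\ \text{ if } r=s=1,\qquad\pi_i=\zeta_i\ \text{ if } r<s.
$$
In both cases $v(\pi_i)=\gamma_i$.

Write a non-zero $g\in S_i$ as $\xi_i^jg_0$ with $g_0\in\cO_i\setminus\xi_i\cO_i$, and define
$$
\nu_i(g)=j\varepsilon_i,\qquad\mu_i(g)=\frac{\ord g_0(0,\zeta_i)}{\varepsilon_i}.
$$
Both functions are additive on products. Neither changes if we add to $g$ an element of larger $\nu_i$. We have $\nu_i\leqslant v$ on $S_i$, with equality on $S_i^*$. If $N<\infty$, then the residue of $\zeta_N$ is transcendental over $k$, and so $\nu_N=v$ on $S_N$.

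For $0\neq g\in R$, write the weighted leading form of $g$ as $h^j g^\flat$ with $h\nmid g^\flat$. By \eqref{xy},
\begin{equation}\label{zero}
\mu_0(g)=j,\qquad-\nu_0(g)=\wt g=ab\,\mu_0(g)+\wt g^\flat.
\end{equation}
Finally, we put
$$
\eta_i=ab-\sum_{j<i}\gamma_j\varepsilon_j,\qquad\quad\tau_i=v(xy\,\pi_0\cdots\pi_{i-1})=-a-b+\sum_{j<i}\gamma_j.
$$
Since $\varepsilon_j\leqslant1$, we have
\begin{equation}\label{sum}
\tau_i+\eta_i\geqslant ab-a-b.
\end{equation}

\begin{lem}\label{newton}
For $i<N$ and $0\neq g\in S_i$,
$$
\mu_{i+1}(g)\leqslant\mu_i(g)\qquad\text{and}\qquad\nu_{i+1}(g)\leqslant\nu_i(g)+(\eta_i-\eta_{i+1})\,\mu_i(g).
$$
\end{lem}

\begin{proof}
Both are equalities for units of $S_i$. So we may assume that $g\in k[\xi_i,\zeta_i]$ and $\xi_i\nmid g$. Let $\mu=\ord g(0,\zeta_i)$. Give $\xi_i,\zeta_i$ the weights $s,r$, and let $W$ be the lowest weight of a term of $g$. Then $W\leqslant r\mu$, and by \eqref{step},
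\begin{equation}\label{W}
\nu_{i+1}(g)=W\varepsilon_{i+1}\leqslant r\mu\,\varepsilon_{i+1}=\gamma_i\varepsilon_i\,\mu_i(g).
\end{equation}
Let $\mu'$ be the multiplicity of $\zeta_i^s-c_{i+1}\xi_i^r$ as a factor of the part of $g$ of weight $W$. Then $\mu_{i+1}(g)=\mu'/\varepsilon_{i+1}$ and $rs\mu'\leqslant W\leqslant r\mu$. Hence $\mu_{i+1}(g)\leqslant\mu/\varepsilon_i=\mu_i(g)$.
\end{proof}

The next lemma bounds the length of the construction.

\begin{lem}\label{finite}
$N$ is finite and $\eta_i\geqslant0$ for all $i\leqslant N$. Moreover,
\begin{equation}\label{izumi}
v(g)\leqslant\nu_i(g)+\eta_i\,\mu_i(g)\qquad(0\neq g\in S_i).
\end{equation}
\end{lem}

\begin{proof}
Let $F$ be a generator of the kernel of the natural map $L\otimes_kR\to L[t]$. It is an irreducible element of $L\otimes_kR=L^{[2]}$. Define $\cO_i^L$, $S_i^L$, $\nu_i$ and $\mu_i$ over $L$ by the same formulas as over $k$.

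Writing $X,Y$ for the variables of $L\otimes_kR$, the polynomial $F$ divides $\Res_t(x(t)-X,\,y(t)-Y)$. The weighted leading form of this resultant is obtained by replacing $x(t),y(t)$ by their leading terms, so its zero set is the curve $h=0$. Thus the leading form of $F$ is a constant times a power of $h$, and $\nu_0(F)=-ab\,\mu_0(F)$.

The function field $\Lambda\subset L(t)$ of the curve $F=0$ has exactly one place at which $x$ has a pole, namely the restriction of $t=\infty$. Its normalised valuation is $\delta v$ for some $\delta>0$. Let $i<N$, and write $F=\xi_i^jF_i$ with $F_i\in\cO_i^L\setminus\xi_i\cO_i^L$. Since $v(\xi_i),v(\zeta_i)>0$ and $F_i$ maps to zero in $L(t)$, the element $F_i$ is not a unit. As $S_i^L$ is a localisation of $L\otimes_kR$, the ring $\cO_i^L/(F_i)$ is a local domain with field of fractions $\Lambda$. By \eqref{xy}, $x$ has a pole at every place dominating this ring. There is thus only one such place, and $F_i$ is irreducible in $L[[\xi_i,\zeta_i]]$.

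By Lemma \ref{branch}, the Newton polygon of $F_i$ is the segment with end points $\zeta_i^{\delta\varepsilon_i}$ and $\xi_i^{\delta v(\zeta_i)}$. Hence $\mu_i(F)=\delta$. Since $r/s\leqslant v(\zeta_i)/\varepsilon_i$, equality holds in \eqref{W} for $F_i$. By induction,
$$
\nu_i(F)=-\delta\eta_i\qquad\text{for every finite } i\leqslant N.
$$
Now write $F=\sum l_j\otimes g_j$, where the $l_j\in L$ are linearly independent over $k$ and $0\neq g_j\in R$. Then $\nu_i(F)=\min_j\nu_i(g_j)\leqslant\min_jv(g_j)\leqslant0$ by \eqref{vv}. Therefore $\eta_i\geqslant0$. As $\eta_i-\eta_{i+1}=\gamma_i\varepsilon_i\geqslant e^{-2}$, it follows that $N<\infty$.

Finally, Lemma \ref{newton} gives $v(g)=\nu_N(g)\leqslant\nu_i(g)+(\eta_i-\eta_N)\mu_i(g)$, which implies \eqref{izumi}.
\end{proof}

For a $k$-derivation $\Delta$ of $R$, consider the column vector
$$
[\Delta]_i=(\Delta\xi_i/\xi_i,\ \Delta\zeta_i)\in S_i^2.
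$$
Logarithmic differentiation gives
\begin{equation}\label{trans}
[\Delta]_0=M\begin{pmatrix}\Delta x/x\\ \Delta y/y\end{pmatrix},\qquad
[\Delta]_{i+1}=M_i\begin{pmatrix}1&0\\0&\pi_i^{-1}\end{pmatrix}[\Delta]_i.
\end{equation}
Here $M=\left(\begin{smallmatrix}\alpha&\beta\\-b\theta_0&a\theta_0\end{smallmatrix}\right)\in\GL_2(\cO_0)$, and $M_i\in\GL_2(\cO_{i+1})$ is
$$
\begin{pmatrix}1&0\\-\theta_{i+1}&1\end{pmatrix}\ \text{ if } r=s=1,\qquad
\begin{pmatrix}\alpha_i&\beta_i\\-r\theta_{i+1}&s\theta_{i+1}\end{pmatrix}\ \text{ if } r<s.
$$

The following comparison is the main step. It shows that if $D$ starts out nearly proportional to another derivation $D_0$, then it remains so along the whole sequence, and that this contradicts \eqref{vv} unless the two are proportional.

\begin{prop}\label{compare}
Assume $a\geqslant2$. Let $D_0$ be a $k$-derivation of $R$ such that $J:=D_0x\,Dy-D_0y\,Dx\neq0$, and let $\kappa>\mu_0(J)$ be an integer. For $0\leqslant i\leqslant N$, consider the statement:
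\begin{itemize}
\item[$(H_i)$] There exist $\omega\in S_i^*$ and a linear form $\psi$ with coefficients in $\cO_i$ such that $\omega[D_0]_i\in\cO_i^2$, $\psi(\omega[D_0]_i)\in\cO_i^*$, and $g:=\psi(\omega[D]_i)$ is non-zero and satisfies
$$
\nu_i(g)\leqslant-\kappa\eta_i,\qquad\mu_i(g)\leqslant\kappa.
$$
\end{itemize}
Then $(H_0)$ is false.
\end{prop}

\begin{proof}
We show that $(H_N)$ is false and that $(H_i)$ implies $(H_{i+1})$. Note that $\kappa\geqslant1$. Assume $(H_i)$ for some $i\leqslant N$, and put
$$
U=(U_1,U_2)=\omega[D_0]_i,\qquad V=(V_1,V_2)=\omega[D]_i,\qquad\sigma=v(\omega)=\nu_i(\omega).
$$
By \eqref{trans},
\begin{equation}\label{det}
\det([D_0]_i,[D]_i)\in\frac{J}{xy\,\pi_0\cdots\pi_{i-1}}\,\cO_i^*,
\end{equation}
and the denominator is a unit of $S_i$ of value $\tau_i$. Both entries of $[D]_i$ have positive value by \eqref{vv}, while $U\in\cO_i^2$. Hence $v(\det(U,[D]_i))>0$, i.e.,
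\begin{equation}\label{one}
\sigma+v(J)-\tau_i>0.
\end{equation}
We have $v(J)\leqslant0$ by \eqref{vv}. Also $ab-a-b>0$, since $2\leqslant a<b$. So \eqref{one} and \eqref{sum} give
\begin{equation}\label{two}
\sigma>\tau_i>-\eta_i.
\end{equation}
If $i=N$, we obtain $\nu_N(g)=v(g)>\sigma>-\eta_N\geqslant-\kappa\eta_N$, a contradiction. Thus $(H_N)$ is false.

Now let $i<N$. Since $\mu_i(J)\leqslant\mu_0(J)\leqslant\kappa-1$, we get $\nu_i(J)\geqslant v(J)-(\kappa-1)\eta_i$ from \eqref{izumi}. Therefore, by \eqref{det}, \eqref{one} and \eqref{two},
\begin{align*}
\nu_i(\det(U,V))&=2\sigma+\nu_i(J)-\tau_i\\
&\geqslant\sigma+(\sigma+v(J)-\tau_i)-(\kappa-1)\eta_i\ >\ -\kappa\eta_i\ \geqslant\ \nu_i(g).
\end{align*}
For $j=1,2$, the element $\psi(U)V_j-U_j\,g$ belongs to $\det(U,V)\,\cO_i$. Hence, if $U_j\in\cO_i^*$, then $V_j$ has the same $\nu_i$ and $\mu_i$ as $g$. By Lemma \ref{newton},
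\begin{equation}\label{three}
U_j\in\cO_i^*\quad\Longrightarrow\quad\nu_{i+1}(V_j)\leqslant-\kappa\eta_{i+1}\ \text{ and }\ \mu_{i+1}(V_j)\leqslant\kappa.
\end{equation}

\smallskip
\noindent
{\it Case} 1: $U_2\in\cO_i^*$. Put $\omega'=\pi_i\omega\in S_{i+1}^*$. By \eqref{trans},
$$
M_i^{-1}\omega'[D_0]_{i+1}=(\pi_iU_1,\,U_2),\qquad M_i^{-1}\omega'[D]_{i+1}=(\pi_iV_1,\,V_2).
$$
By \eqref{three}, $(H_{i+1})$ holds with $\omega'$ and the second row of $M_i^{-1}$.

\smallskip
\noindent
{\it Case} 2: $U_2\notin\cO_i^*$. Then $U_2/\pi_i\in\cO_{i+1}$, and $U_1\in\cO_i^*$ because $\psi(U)$ is a unit. By \eqref{trans},
$$
M_i^{-1}\omega[D_0]_{i+1}=(U_1,\,U_2/\pi_i),\qquad M_i^{-1}\omega[D]_{i+1}=(V_1,\,V_2/\pi_i).
$$
By \eqref{three}, $(H_{i+1})$ holds with $\omega$ and the first row of $M_i^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pencil}]
Since $m\nmid n$, we have $2\leqslant a<b$. Put $A=Dx$ and $B=Dy$. If $A=0$, then $f_y=0$; if $B=0$, we take $Q=0$. So assume $AB\neq0$.

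By \eqref{zero} and \eqref{izumi}, $\wt g^\flat\leqslant-v(g)$ for $0\neq g\in R$. Hence \eqref{vv} gives $\wt A^\flat<a$ and $\wt B^\flat<b$. Therefore
$$
A^\flat\in k^*,\qquad B^\flat\in k^*x^l\quad\text{for some } l\geqslant0\text{ with } la<b.
$$

Suppose $\mu_0(A)>\mu_0(B)$. Take $D_0=\partial_x$ and $\kappa=\mu_0(A)$, so that $J=B$. With $\omega=x$ and $\psi$ the first row of $M^{-1}$, we get $g=A$. Then $(H_0)$ holds by \eqref{zero}, contradicting Proposition \ref{compare}. If $\mu_0(B)>\mu_0(A)$, we reach the same contradiction with $D_0=\partial_y$, $\kappa=\mu_0(B)$, $\omega=y$ and the second row of $M^{-1}$; here $J=-A$ and $g=B$.

Thus $\mu_0(A)=\mu_0(B)=:\kappa$. Choose $P\in k[x]$ of degree at most $l$ such that $J=B-PA$ has the least possible weighted degree, where $\wt0=-\infty$. As the leading form of $B$ can be cancelled, we have $\deg P=l$ and $\wt J<ab\kappa+la$.

We claim that $J=0$. Suppose not. If $\mu_0(J)\geqslant\kappa$, then the leading form of $J$ is $h^\kappa$ times a form of weight less than $la$. Such a form is a constant multiple of $x^{l'}$ with $l'<l$, which contradicts the choice of $P$. So $\mu_0(J)<\kappa$. Take $D_0=\partial_x+P\partial_y$. Both entries of $M^{-1}[D_0]_0=(1/x,\,P/y)$ are units of $S_0$. Choose an entry of least value, let $\omega$ be its inverse, and let $\psi$ be the corresponding row of $M^{-1}$. Then $g=A$ or $g=B/P$. In either case $\nu_0(g)=-ab\kappa$ and $\mu_0(g)=\kappa$. So $(H_0)$ holds, which is again a contradiction.

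Hence $B=PA$, i.e., $D_0=\partial_x+P\partial_y$ kills $f$. The derivation $D_0^p=P^{(p-1)}(x)\,\partial_y$ then kills $f$ too. Since $f_y\neq0$, we get $P^{(p-1)}=0$. So no exponent occurring in $P$ is congruent to $-1$ modulo $p$, and $P=Q'(x)$ with $\deg Q=l+1$. As $(l+1)a<a+b$, the theorem follows.
\end{proof}

\begin{cor}\label{fy}
In the situation \eqref{setting}, there exist $x_1,y_1$ such that $R=k[x_1,y_1]$ and $f\in k[x_1,y_1^p]$.
\end{cor}

\begin{proof}
Choose the coordinates $x,y$ so that $m+n$ is least and $m\leqslant n$. If $m=0$, then $f\in k[x]$; for otherwise $y$ would be algebraic over $k(x,f)\subset L$, and $R\subset L$. Let $m>0$. Then $m\nmid n$, since otherwise $y-c_0x^b\in R$ would have smaller degree than $y$, by \eqref{c0}. So Theorem \ref{pencil} applies. We take $(x_1,y_1)=(x,y)$ in its first case and $(x_1,y_1)=(y-Q(x),\,x)$ in its second case. In both cases $\partial f/\partial y_1=0$.
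\end{proof}

\section{The generic fibre of a line}

Throughout this section, $k$ is algebraically closed and $f\in k[X,Y]$ is a line. Let $L$ be an algebraic closure of $k(f)$. We denote by $C_\lambda$ the fibre of $f:\A^2\to\A^1$ over $\lambda\in k$, and by $C$ the geometric generic fibre, a curve over $L$. We prove:

\begin{thm}\label{generic}
The curve $C$ is integral and its normalisation is $\A^1_L$.
\end{thm}

We first describe the pencil at infinity. The following lemma belongs to the theory of curves with one place at infinity, due to Moh (\cite{Mo1}) and, in characteristic $p$, to Ganong (\cite{Ga1}). We include a proof of the form which we need.

\begin{lem}\label{model}
There is a smooth projective surface $S\supset\A^2$ on which $f$ extends to a morphism $\phi:S\to\bP^1$ such that:
\begin{enumerate}
\item[\rm(i)] $S\setminus\A^2$ is the union of $\phi^{-1}(\infty)$ and a smooth rational curve $H$.
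\item[\rm(ii)] $\phi^*(0)$ is the closure $\Gamma$ of $C_0$.
\item[\rm(iii)] The geometric generic fibre $\overline C$ of $\phi$ is integral.
\item[\rm(iv)] $q:=H\cdot\Gamma$ is a power of $p$, possibly $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Starting from $\bP^2$, we repeatedly blow up the unique point at infinity of the closure $\Gamma$ of $C_0$. On each surface so obtained, the boundary is a tree of smooth rational curves with normal crossings. Its components form a basis of the Picard group, and their intersection matrix is unimodular. Let $\Delta$ denote the polar divisor of $f$.

Suppose that all boundary components are poles of $f$ and that $\Gamma$ meets only one of them, say $E$, at the point $z$. This is the case on $\bP^2$. Let $\mu=\Gamma\cdot E$ and let $n$ be the coefficient of $E$ in $\Delta$. As $\Delta\sim\Gamma$, unimodularity shows that $\mu$ divides all coefficients of $\Delta$. Hence $n\geqslant\mu\geqslant\mult_z\Gamma$. Blow up $z$. The order of $f$ along the new curve $E_1$ is $\mult_z\Gamma-n$.

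If $n>\mult_z\Gamma$, then $E_1$ is a pole. We continue to blow up as long as $\Gamma$ passes through a crossing point of the boundary. This takes finitely many steps, since the intersection numbers of $\Gamma$ with the two components follow the Euclidean algorithm. Let $\xi,\zeta$ be local coordinates at $z$ with $E=\{\xi=0\}$. The curves created in these steps are given by monomial valuations with weights $s>r$ for $\xi,\zeta$. Along such a curve $f$ has order at most $r\mu-sn<0$. We are thus back in the situation of the previous paragraph.

This cannot go on indefinitely: while all boundary components are poles we have $\Gamma^2=\Gamma\cdot\Delta>0$, and $\Gamma^2$ drops at each blow-up. So at some stage $n=\mu=\mult_z\Gamma$. After blowing up $z$, the function $f$ has order $0$ along $H:=E_1$, and $\Gamma$ is disjoint from $\Delta$. Hence $f$ is a morphism on this surface $S$, and (i) and (ii) hold. Since $\phi$ is proper and flat and has the integral fibre $\Gamma$, (iii) follows.

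By unimodularity again, $q$ divides $\Delta=\phi^*(\infty)$. Suppose that a prime $l\neq p$ divides $q$. Let $\widehat S$ be the base change of $S$ to the completion $k[[1/f]]$ of $\bP^1$ at $\infty$. The divisor of $f$ on the regular scheme $\widehat S$ is divisible by $l$, so adjoining $f^{1/l}$ defines an \'etale $\mathbb Z/l$-torsor over $\widehat S$. This torsor is trivial by proper base change, because the reduced closed fibre is a tree of projective lines. So $f$ is the $l$-th power of a regular function on the generic fibre of $\widehat S$. By (iii), such a function lies in $k((1/f))$, which is absurd. This proves (iv).
\end{proof}

Put $V=H^1_c(C,\Ql)$, and let $P$ be the wild inertia group at $0\in\A^1$.

\begin{lem}\label{tame}
$V^P=V$.
\end{lem}

\begin{proof}
Let $\cF^j=R^jf_!\Ql$. The fibres of $f$ are affine curves, so $\cF^j=0$ for $j\neq1,2$. The Leray spectral sequence gives $H^0_c(\A^1,\cF^1)=H^1_c(\A^2,\Ql)=0$. Thus $\cF^1$ has no non-zero section with finite support, and $\dim H^1_c(C_\lambda,\Ql)\leqslant\dim V$ for all $\lambda\in k$. Since $C$ is integral, $\cF^2$ is generically constant of rank one, while all its stalks are non-zero. It follows that $\chi(C_\lambda)\geqslant\chi(C)$ for all $\lambda$.

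Applying Theorem \ref{gos} to $\cF^1$ and $\cF^2$, we get
$$
1=\chi(\A^2)=\chi(C)+\sum_{\lambda\in k}\bigl(\chi(C_\lambda)-\chi(C)\bigr)+\sum_{\lambda\in\bP^1(k)}\Sw_\lambda(V).
$$
As $\chi(C_0)=1$, this becomes
$$
0=\sum_{\lambda\in k^*}\bigl(\chi(C_\lambda)-\chi(C)\bigr)+\sum_{\lambda\in\bP^1(k)}\Sw_\lambda(V).
$$
All terms are non-negative. Therefore $\Sw_0(V)=0$.
\end{proof}

\begin{lem}\label{wild}
$V^P=0$.
\end{lem}

\begin{proof}
We use the notation of Lemma \ref{model}. We first resolve the fibre $\Gamma$ and show that the right side of the formula in Theorem \ref{acampo} equals $2$. If $q=1$, then $\Gamma\cong\bP^1$ and this is clear. So let $q>1$.

At each stage of the resolution, the point at infinity of the strict transform $\Gamma$ has local coordinates $\xi,\zeta$ such that
$$
f=\xi^ng,\qquad \mu:=\ord g(0,\zeta)\ \text{ is a power of } p,
$$
where $g$ is a local equation of $\Gamma$. As $\Gamma$ has one place at infinity, $g$ is analytically irreducible. At the first stage $H=\{\xi=0\}$, $n=0$ and $\mu=q$. At all later stages $n>0$. We stop when $\mu=1$; the fibre then has simple normal crossings.

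Suppose $\mu>1$, and let $r,s$ be as in Lemma \ref{branch}. Then $s\mid\mu$, so $s$ is a power of $p$. Blow up the point of $\Gamma$ repeatedly until the monomial valuation with weights $(s,r)$ for $(\xi,\zeta)$ appears as a curve $E$. The new curves form a toric chain joining the strict transforms of $\xi=0$ and $\zeta=0$. The member $E^-$ meeting $\xi=0$ has weights $(s^-,1)$ with $s^-\geqslant s/r$. The member $E^+$ meeting $\zeta=0$ has weights $(1,r^+)$ with $r^+\geqslant r/s$. The curves $E^-,E,E^+$ need not be distinct. By Lemma \ref{branch}, their multiplicities in the fibre are
$$
N^-=s^-n+\mu,\qquad N^+=n+\mu r/s,\qquad N_E=sN^+.
$$
The curve $\Gamma$ meets the chain at one point, lying in the open torus of $E$, with intersection number $\mu/s$. The next stage takes place at this point. The process ends by embedded resolution of curves.

We compute the contribution of this chain to $\sum[N_i]\chi(E_i^\circ)$. The open tori of its members have Euler characteristic $0$. We must remove the point $E\cap\Gamma$ and add the point $E^+\cap\{\zeta=0\}$. Together these give $[N^+]-[sN^+]=0$, because $s$ is a power of $p$. At the first stage only, the curve $\xi=0$ is not part of the fibre, and we must also add the point $E^-\cap H$, which gives $[N^-]=[q]=1$. Finally, $\Gamma^\circ=C_0$ contributes $1$. The total is $2$.

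As $\overline C$ is integral, $H^0$ and $H^2$ each contribute $1$ to the left side of the formula. Hence $H^1(\overline C,\Ql)^P=0$.

Let $\Sigma=\overline C\setminus C$. It is the set of points of the geometric generic fibre of $H\to\bP^1$. This map has degree $q$ and has just one point above $0$. So $|\Sigma|$ is a power of $p$, and the inertia group $I$ at $0$ acts transitively on $\Sigma$. The number of $P$-orbits divides $|\Sigma|$. It is also prime to $p$, since $I/P$ has order prime to $p$. Thus $P$ acts transitively, and $(\Ql^\Sigma/\Ql)^P=0$. The exact sequence
$$
0\longrightarrow\Ql^\Sigma/\Ql\longrightarrow V\longrightarrow H^1(\overline C,\Ql)\longrightarrow0
$$
now shows that $V^P=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
The curve $C$ is integral by Lemma \ref{model}(iii), and $H^1_c(C,\Ql)=0$ by Lemmas \ref{tame} and \ref{wild}. Let $\widetilde C$ be its normalisation, of genus $g$ and with $j\geqslant1$ places at infinity. The map $H^1_c(C,\Ql)\to H^1_c(\widetilde C,\Ql)$ is surjective, and its target has dimension $2g+j-1$. Hence $g=0$ and $j=1$.
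\end{proof}

\section{On Theorems B, C and D}

In this section $k$ is an arbitrary field of characteristic $p$. We take the degree of every constant polynomial to be $0$.

Let $f\in k[X,Y]$ be a line, and let $u,w$ be the images of $X,Y$ in $k[X,Y]/(f)=k[t]$. Since the curve $f=0$ is smooth over $k$, we have
\begin{equation}\label{chain}
f_X(u,w)\,u'+f_Y(u,w)\,w'=0,\qquad\bigl(f_X(u,w),\,f_Y(u,w)\bigr)k[t]=k[t].
\end{equation}

We now combine the two preceding sections to prove Theorem B.

\begin{thm}\label{degree}
Let $k[u,w]=k[t]$, $m=\deg u$ and $n=\deg w$. Suppose $0<m<n$ and $m\nmid n$. Then either $u\in k[t^p]$, or $w-Q(u)\in k[t^p]$ for some $Q\in k^{[1]}$ with $\deg Q(u)<m+n$.
\end{thm}

\begin{proof}
Let $f\in k[X,Y]$ generate the ideal of relations between $u$ and $w$. Then $\deg_Yf=[k(t):k(u)]=m$, and likewise $\deg_Xf=n$. The polynomial $f$ is also a line over an algebraic closure $\overline k$ of $k$.

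Let $L$ be an algebraic closure of $\overline k(f)$. By Theorem \ref{generic}, the normalisation of the geometric generic fibre of $f$ gives an embedding of $\overline k[X,Y]$ in $L^{[1]}$ which sends $f$ into $L$. This parametrisation of the fibre is birational, so the images of $X$ and $Y$ have degrees $\deg_Yf=m$ and $\deg_Xf=n$. We are thus in the situation of Theorem \ref{pencil}.

If $f_Y=0$, then $u'=0$ by \eqref{chain}. Otherwise $f_X+Q'(X)f_Y=0$, where $Q\in\overline k[X]$ and $m\deg Q<m+n$. Then $Q'=-f_X/f_Y$ has coefficients in $k$. Deleting the terms of $Q$ whose exponents are divisible by $p$, we may assume that $Q\in k[X]$. Now \eqref{chain} shows that $f_Y(u,w)\neq0$ and $w'=Q'(u)u'$. Hence $w-Q(u)\in k[t^p]$.
\end{proof}

Next we prove Theorem C.

\begin{thm}\label{tower}
Let $f$ be a line in $R=k^{[2]}$ and let $R_i=k[R^{p^i},f]$.
\begin{enumerate}
\item[\rm(i)] For every $i\geqslant0$ there exist $x_i,y_i$ such that $R_i=k[x_i,y_i]$, $f\in x_i+k[x_i^p,y_i^p]$ and $R_{i+1}=k[x_i,y_i^p]$.
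\item[\rm(ii)] $R_r=k[f]^{[1]}$ for some $r\geqslant0$.
\item[\rm(iii)] If $k$ is perfect, then $R/(f-\lambda)=k^{[1]}$ for every $\lambda\in k$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) and (ii). Write $R/(f)=k[t]$. Choose coordinates $x,y$ of $R$ whose images $u,w$ have degrees $m\leqslant n$ with $m+n$ least. Call this least value $d(R,f)$.

If $m=0$, then $x-u$ generates $(f)$. So $f$ is a coordinate, and both assertions are clear.

Let $m>0$. Then $m\nmid n$, by minimality. According to the two cases of Theorem \ref{degree}, put $(x_0,y_0)=(x,y)$ or $(x_0,y_0)=(y-Q(x),\,x)$. The images $u_0,w_0$ of $x_0,y_0$ satisfy
\begin{equation}\label{drop}
u_0'=0,\qquad\frac{\deg u_0}{p}+\deg w_0<m+n.
\end{equation}
In the second case the inequality holds because $\deg u_0<m+n<2n$.

As $k[u_0,w_0]=k[t]$, we have $w_0'\neq0$. By \eqref{chain}, $\partial f/\partial y_0$ is congruent to $0$ modulo $f$, and $\partial f/\partial x_0$ is congruent to a non-zero constant. Both derivatives have smaller total degree than $f$, so these congruences are equalities. After rescaling $x_0$, we get $f\in x_0+k[x_0^p,y_0^p]$. Therefore
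$$
R_1=k[x_0^p,y_0^p,f]=k[x_0,y_0^p].
$$

Since $R$ is free over $R_1$, the ring $R_1/fR_1$ is the image of $R_1$ in $k[t]$, which is $k[t^p]$. Thus $f$ is a line in $R_1$. As polynomials in $t^p$, the images of $x_0$ and $y_0^p$ have degrees $(\deg u_0)/p$ and $\deg w_0$. So $d(R_1,f)<d(R,f)$ by \eqref{drop}. Since $R_{i+1}=k[R_1^{p^i},f]$, both assertions follow by induction on $d(R,f)$.

\smallskip
(iii) Let $B=R/(f-\lambda)$. By (i), $\partial f/\partial x_0=1$, so $B$ is smooth and in particular reduced. Write $R_r=k[f,g]$ and $q=p^r$. As $k$ is perfect, the image of $R_r$ in $B$ is the ring $B^q$ of $q$-th powers. Hence the image of $g$ is $z^q$ for some $z\in B$, and $B^q=k[z^q]=(k[z])^q$. Since $B$ is reduced, $B=k[z]$. As $\dim B=1$, we conclude that $B=k^{[1]}$.
\end{proof}

Theorem D is contained in the next result.

\begin{thm}\label{list}
Let $k$ be perfect, and let $\mathcal E$ be the set of pairs $(u,w)$ such that $k[u,w]=k[t]$ and $w'=1$.
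\begin{enumerate}
\item[\rm(a)] Every pair generating $k[t]$ is carried into $\mathcal E$ by an automorphism of the plane.
\item[\rm(b)] $\mathcal E$ consists precisely of the pairs obtained from $(0,t)$ by the operations {\rm(I)}, {\rm(II)} and {\rm(III)} of Theorem D.
\end{enumerate}
\end{thm}

\begin{proof}
(a) In the coordinates $x_0,y_0$ of Theorem \ref{tower}(i), we have $u'=0$ by \eqref{chain}. Differentiating a relation $t=G(u,w)$, we see that $w'\in k^*$. It remains to rescale $w$.

\smallskip
(b) The operations (I) and (II) preserve $\mathcal E$, and their inverses are operations of the same kind. If $(u,w)\in\mathcal E$, then $k[u^p,w]$ contains $k[u^p,w^p]=k[t^p]$. As $w-t\in k[t^p]$, it contains $t$. So (III) also preserves $\mathcal E$. Conversely, if $(z^p,w)\in\mathcal E$, then clearly $(z,w)\in\mathcal E$.

It is therefore enough to reduce any $(u,w)\in\mathcal E$ to $(0,t)$ by (I), (II) and extraction of $p$-th roots of the first entry. This is immediate if $\deg w=1$. Let $\deg w>1$, so that $u\notin k$. We show that $\deg u+\deg w$ can be lowered.

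\smallskip
\noindent
{\it Case} 1: $\deg u\geqslant\deg w$. If $\deg w\mid\deg u$, we use (I). Otherwise we apply Theorem \ref{degree} to $(w,u)$. As $w'\neq0$, it gives $u-Q(w)=z^p$ with $p\deg z<\deg u+\deg w<2\deg u$. So we pass to $(z,w)$.

\smallskip
\noindent
{\it Case} 2: $\deg u<\deg w$ and $u'=c\in k$. If $c=0$, we extract the $p$-th root of $u$. If $c\neq0$, then $u-cw=z^p$ with $\deg z<\deg w$. We pass successively to $(z^p,w)$, $(z,w)$ and $(z,\,w+z^p/c)=(z,\,u/c)$.

\smallskip
\noindent
{\it Case} 3: $\deg u<\deg w$ and $u'\notin k$. Write $w=Q(u)+w_1$, where either $w_1=0$ or $\deg u\nmid\deg w_1$. If $\deg w_1>\deg u$, then Theorem \ref{degree} applied to $(u,w_1)$ shows that $u'$ divides $w_1'$. Then $u'$ divides $w'=1$, which is impossible. So $\deg w_1<\deg u$ and $\deg Q>1$. The equation $Q'(u)u'=1-w_1'$ now forces $Q'\in k$. Hence $p\mid\deg Q$, and (II) removes the leading term of $w$.
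\end{proof}

\section{Injective endomorphisms and linear hypersurfaces}

Every automorphism of the plane is a composite of affine and triangular automorphisms (\cite{Ju}, \cite{vdK}). Theorem E is therefore a consequence of the following result, whose proof does not use section 4.

\begin{thm}\label{inj}
Let $k$ be algebraically closed, $R=k^{[2]}$ and $f,g\in R$. Then the following statements are equivalent:
\begin{enumerate}
\item[\rm(i)] The map $(f,g):k^2\to k^2$ is injective.
\item[\rm(ii)] $R^q\subset k[f,g]$ for some power $q$ of $p$.
\item[\rm(iii)] There is a chain $R=B_0\supset B_1\supset\cdots\supset B_r=k[f,g]$ such that, for each $i<r$, we have $B_i=k[x_i,y_i]$ and $B_{i+1}=k[x_i,y_i^p]$ for some $x_i,y_i$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $B=k[f,g]$. The implication $\rm(iii)\Rightarrow(i)$ is clear.

\smallskip
\noindent
$\rm(i)\Rightarrow(ii):$ The map is dominant and has separable degree one. So $R^q$ lies in the field of fractions of $B$ for some $q$. The map is also surjective, by the Ax--Grothendieck Theorem (\cite{Ax}). Let $z\in R$ and write $z^q=b_1/b_2$, with $b_1,b_2$ coprime in $B$. By surjectivity, $b_1$ vanishes at every zero of $b_2$ in the target plane. Hence $b_2\in k^*$ and $z^q\in B$.

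\smallskip
\noindent
$\rm(ii)\Rightarrow(iii):$ Assume $B\neq R$. By induction on the degree of the extension, it is enough to find coordinates $x,y$ of $R$ such that $B\subset k[x,y^p]$. As $B$ is normal and $R$ is integral over it, the fields of fractions form a non-trivial purely inseparable extension. So the Jacobian determinant of $f,g$ is zero.

If all partial derivatives of $f$ and $g$ vanish, any coordinates will do. Otherwise we may assume that $f$ has a non-zero partial derivative. Let $L$ be an algebraic closure of $k(f)$ and let $t=g^{1/q}$. Then $R\subset k[f^{1/q},g^{1/q}]\subset L[t]$, and \eqref{setting} holds. By Corollary \ref{fy}, there are coordinates $x,y$ with $f_y=0$. Then $f_x\neq0$ and $f_xg_y=0$. Hence $g_y=0$, and $B\subset k[x,y^p]$.
\end{proof}

We end by returning to the rings $A=A(r_1,\ldots,r_d,f)$ of \eqref{A}. For a non-trivial line $f$, \cite[Theorem 3.7]{adv} states that $A^{[1]}=k^{[d+3]}$ and $A\neq k^{[d+2]}$. Over a perfect field, Theorem D lists all the lines $f$ which can occur. We also obtain the following.

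\begin{cor}
Let $k$ be perfect, $f\in k[Z,T]$ a non-trivial line and
$$
G=X_1^{r_1}\cdots X_d^{r_d}Y-f(Z,T)\in B:=k[X_1,\ldots,X_d,Y,Z,T],\qquad r_i>1.
$$
\begin{enumerate}
\item[\rm(a)] For every $\lambda\in k$, the ring $A_\lambda=B/(G-\lambda)$ satisfies $A_\lambda^{[1]}=k^{[d+3]}$ and $A_\lambda\neq k^{[d+2]}$.
\item[\rm(b)] There is a subring $B'=k[G]^{[d+2]}$ of $B$ such that $B^q\subset B'$ for some power $q$ of $p$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) By Theorem \ref{tower}(iii), $f+\lambda$ is a line. It is not a coordinate, since $f$ is not. Now apply \cite[Theorem 3.7]{adv} to $f+\lambda$.

(b) By Theorem \ref{tower}(ii), $k[Z^q,T^q,f]=k[f,g]$ for some $g$ and some power $q$ of $p$. Take $B'=k[X_1,\ldots,X_d,Y,f,g]=k[X_1,\ldots,X_d,Y,G,g]$.
\end{proof}

\end{document}
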